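\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathfrak m}
\newcommand{\sumprim}{\sideset{}{^*}\sum}

\title{On higher-power moments of the lattice point remainder of an arbitrary oval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P(x)$ be the error term in counting the lattice points of $z+\sqrt x\,\Omega$, where $\Omega$ is any smooth convex planar domain of positive curvature. We prove that $\int_1^T|P(x)|^pdx\ll T^{1+p/4}$ for every $p<19/2$, and we obtain an asymptotic formula for $\int_1^TP^k(x)dx$ for every integer $2\le k\le9$. Thus the nine moments known in the divisor problem exist without any arithmetic hypothesis on the domain or its centre.
\end{abstract}

\section{Introduction and main results}

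\subsection{Notations}

An \emph{oval} is a compact convex set $\Omega\subset\R^2$, with $0$ in its interior, whose boundary is $C^\infty$ and has positive curvature. Let $h(\xi)=\max_{y\in\Omega}y\cdot\xi$, and let $\rho(\xi)$ be the radius of curvature at the boundary point with outer normal $\xi$. For $z\in\R^2$ put
\begin{equation}
P(x):=\#\big(\Z^2\cap(z+\sqrt x\,\Omega)\big)-|\Omega|x .
\end{equation}
Write $e(t)=e^{2\pi it}$. For $\xi\in\Z^2\setminus\{0\}$ let $a(\xi):=\rho(\xi)^{1/2}|\xi|^{-3/2}e(z\cdot\xi-3/8)$, and define
\begin{gather}
s_{k;l}:=\sum_{h(\xi_1)+\dots+h(\xi_l)=h(\xi_{l+1})+\dots+h(\xi_k)}
a(\xi_1)\cdots a(\xi_l)\,\overline{a(\xi_{l+1})\cdots a(\xi_k)},\\
B_k:=\sum_{l=1}^{k-1}\binom kl s_{k;l}.
\end{gather}
Section 5 shows that these series converge absolutely for $k\le9$.

A star on a sum restricts it to primitive lattice vectors. The number $\varepsilon>0$ is small and fixed, and $X\lessapprox Y$ means $X\ll H^{C\varepsilon}Y$ with $C$ absolute, where $H$ is the size of the frequencies under consideration. Implied constants may depend on $\Omega$, on $\varepsilon$ and on fixed exponents, but never on $z$. We write $\E$ for an average.

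\subsection{Introduction}

The error term $\Delta(x)$ of the divisor problem and the error term of the circle problem are both expected to be $O(x^{1/4+\varepsilon})$. This is equivalent to the bound $O(T^{1+p/4+\varepsilon})$ for all their $p$-th moments. Ivi\'c \cite{Iv} obtained that bound for $p\le35/4$, and Heath-Brown \cite{HB} for $p\le28/3$. Tsang \cite{Ts} evaluated the third and fourth moments. Heath-Brown showed that the first nine normalized moments converge, and Zhai \cite{Z} found their main terms with a power saving. Later work is surveyed in \cite{Z2}.

These proofs depend on the frequencies in Vorono\"i's formula being the numbers $\sqrt n$. The small frequencies are handled by algebraic lower bounds for sums of square roots. The large ones are handled by the Hal\'asz--Montgomery method, in which $d(n)$ or $r(n)$ is majorized by a smooth weight on the integers.

For a general oval, and already for a general ellipse, the frequencies are the real numbers $h(\xi)$, and neither device is available. The pointwise theory survives: Huxley \cite{Hu} proved $P(x)\ll x^{131/416+\varepsilon}$ for every oval. The theory of moments has lagged far behind. The mean square is understood through the work of Bleher \cite{Bl}, Nowak \cite{No}, and Iosevich, Sawyer and Seeger \cite{ISS}, and Bleher proved that $x^{-1/4}P(x)$ has a limiting distribution. Some higher $L^p$ norms have been bounded after a further average over the centre; see Colzani, Gariboldi and Gigante \cite{CGG}. We know of no published asymptotic formula beyond the mean square for a general oval with a fixed centre.

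\subsection{New results on higher-power moments of $P(x)$}

We show that the first nine moments need no arithmetic.

\medskip\noindent{\bf Theorem 1.} {\it Let $\Omega$ be an oval and $0<p<19/2$. Then, uniformly in $z$,}
\begin{equation}
\int_1^T|P(x)|^p\,dx\ll T^{1+p/4}.
\end{equation}
{\it Moreover $T^{-1-p/4}\int_1^T|P(x)|^pdx$ has a limit as $T\to\infty$.}

\medskip\noindent{\bf Theorem 2.} {\it For every oval, every $z$ and every integer $2\le k\le9$,}
\begin{equation}\label{asym}
\int_1^TP^k(x)\,dx=\frac{B_k}{(1+k/4)(2\pi)^k}\,T^{1+k/4}+o(T^{1+k/4}).
\end{equation}
{\it Suppose in addition that every nonzero number $\pm h(\xi_1)\pm\dots\pm h(\xi_k)$ has modulus $\gg(\max|\xi_i|)^{-C}$ for some constant $C$. Then the error term is $O(T^{1+k/4-\delta})$ for some $\delta>0$.}

\medskip
The following spacing theorem takes the place of the algebraic information about square roots.

\medskip\noindent{\bf Theorem 3.} {\it Let $(k,\omega)$ be $(4,7/2)$ or $(5,23/6)$. For every oval, the number of solutions of}
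\[
|h(\xi_1)+\dots+h(\xi_k)-h(\xi_{k+1})-\dots-h(\xi_{2k})|\le H^{-\omega}
\]
{\it with $\xi_i\in\Z^2$ and $0<|\xi_i|\le H$ is $O(H^{4k-1-\omega+\varepsilon})$.}

\medskip\noindent{\bf Remark 1.1.} By the pigeonhole principle, the bound in Theorem 3 is best possible apart from the $\varepsilon$. By Liouville's inequality, the extra hypothesis in Theorem 2 holds for every ellipse defined by a quadratic form with real algebraic coefficients.

\medskip\noindent{\bf Remark 1.2.} The exponent $19/2$ exceeds Heath-Brown's $28/3$, but we claim no new moment for $\Delta(x)$ or for the disc. There Ivi\'c's method gives more. It reaches $262/27$ for $\Delta(x)$ (see \cite{Z2}), and $836/83$ for the centred disc with the recent pointwise bound of Cen, Gao, Zhang and Zhang \cite{CGZZ}. Our method does not reach the tenth moment of a general oval.

\medskip\noindent{\bf Remark 1.3.} The proof cuts each exponential sum into narrow sectors by $L^6$ decoupling. After an affine change of variables, all the sectors become one model sum attached to a parabola, evaluated at different lattices. These lattices have bounded density with respect to Haar measure. The invariance of Haar measure then supplies an extra parameter to average over, which allows $L^{12}$ decoupling. Finally, positivity carries the resulting eighth and tenth moments to arbitrarily long intervals.

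Several ingredients come from earlier work. Normalizing short arcs by unimodular maps is the basis of the method of Iwaniec and Mozzochi \cite{IM}. Decoupling entered that method through Bourgain and Watt \cite{BW} and Li and Yang \cite{LY}. Elkies and McMullen \cite{EM} studied points near a parabola by means of the space of affine lattices. The idea of extracting a two-term distribution estimate, like our Lemma 3.1, from a theorem of Guth and Maldague is taken from \cite{CGZZ}. The iteration in Lemma 3.3 is of the kind used in \cite{PS,BHS}, and decoupling for multi-parameter families of plane curves appears in \cite{CGY,LLO}.

\section{Some Preliminary Lemmas}

\noindent{\bf Lemma 2.1.} {\it Let $n\in\{2,3\}$ and $p=n(n+1)$. Let $\gamma$ be a smooth curve in $\R^n$, defined on a compact interval, with $\det(\gamma',\dots,\gamma^{(n)})\ne0$. Put $\Gamma=(1,\gamma)$ and, for a fixed $C$,
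\[
\Pi(u,\delta)=\Big\{\sum_{i=0}^nc_i\Gamma^{(i)}(u):\ C^{-1}\le c_0\le C,\ |c_i|\le C\delta^i\Big\}.
\]
If $u$ runs over a $\delta$-separated set and $\widehat{f_u}$ is supported in $\Pi(u,\delta)$, then}
\[
\Big\|\sum_uf_u\Big\|_p^p\ll\delta^{1-p/2-\varepsilon}\sum_u\|f_u\|_p^p .
\]

\begin{proof}
This is the conical form of the theorems of Bourgain and Demeter \cite{BD} and of Bourgain, Demeter and Guth \cite{BDG}; see \cite[Section 7]{BGHS}.
\end{proof}

We shall apply Lemma 2.1 to functions that are periodic in the first two variables, with norms taken over one period. To justify this, multiply by $\phi(x'/R)$, where $x'$ denotes those two variables and $\widehat\phi\in C_c^\infty$, and let $R\to\infty$.

For the next lemma, fix a compact part of the cone $\{\zeta_1\zeta_3=\zeta_2^2,\ \zeta_1>0\}$. Let $f$ be a Schwartz function with $\widehat f$ supported within $R^{-1}$ of it. Write $f=\sum f_\theta$, where $\theta$ runs over sectors of aperture $R^{-1/2}$. For dyadic $s\in[R^{-1/2},1]$ and a sector $\tau$ of aperture $s$, tile $\R^3$ by boxes $U$ of dimensions $Rs^2\times Rs\times R$, taken along the generator, the other tangent direction and the normal of $\tau$. Put
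\[
E(U)=|U|^{-1}\int\sum_{\theta\subset\tau}|f_\theta|^2\,W_U,
\]
where the weight $W_U$ is $\asymp1$ on $U$ and decays like a large fixed power away from $U$.

\medskip\noindent{\bf Lemma 2.2.} {\it For every $\alpha>0$,}
\[
\alpha^4\,|\{|f|>\alpha\}|\ll R^\varepsilon\sum_s\sum_\tau\ \sum_{U:\ E(U)\gg R^{-\varepsilon}s^2\alpha^2}|U|\,E(U)^2 .
\]

\begin{proof}
After a linear change of variables this is the amplitude-dependent wave envelope estimate of Guth and Maldague \cite[Theorem 2]{GM}.
\end{proof}

\noindent{\bf Lemma 2.3.} {\it Let $\omega_j$ be finitely many real numbers, let $|a_j|\le b_j$, and put $\mathcal J=L^{-1}\int_0^L|\sum_jb_je(t\omega_j)|^{2k}dt$. Then the mean of $|\sum_ja_je(t\omega_j)|^{2k}$ over any interval of length at least $L$ is $O(\mathcal J)$. So is the sum of $b_{j_1}\cdots b_{j_{2k}}$ over the solutions of $|\omega_{j_1}+\dots+\omega_{j_k}-\omega_{j_{k+1}}-\dots-\omega_{j_{2k}}|\le1/L$.}

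\begin{proof}
Expand the $2k$-th powers and integrate against translates of $(1-2|t|/L)_+$. The Fourier transform of this function is nonnegative, and is $\gg L$ on $[-1/L,1/L]$.
\end{proof}

\section{Mean values of a model sum}

In this section $y$ is averaged over the torus $\R^2/\Lambda^*$, where $\Lambda^*$ is dual to the lattice of summation. We often use the following fact. If $\Lambda$ has covolume $\asymp1/n$, then its primitive vectors in a fixed compact subset of $\{\eta_1>0\}$ have slopes $\eta_2/\eta_1$ that are $\gg1/n$ apart.

\medskip\noindent{\bf Lemma 3.1.} {\it Let $n,R\ge1$ and let $\Lambda$ have covolume $\asymp1/n$. Let
\[
g(y,r)=\sumprim_{\eta\in\Lambda}a_\eta\,e(y\cdot\eta+r\eta_2^2/\eta_1),
\]
where $|a_\eta|\le1$ and $\eta$ lies in a fixed compact subset of $\{\eta_1>0\}$. Let $r$ be averaged over an interval of length $\asymp R$. Then for $p\ge6$ and $V\ge1$,}
\[
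\E\big(|g|^p\,1_{|g|\le V}\big)\ll n^{3+O(\varepsilon)}\big(V^{p-6}+V^{p-4}R^{-1}\big).
\]

\begin{proof}
Since $|g|\ll n$, it suffices to prove for $1\le\alpha\ll n$ that
\begin{equation}\label{dist}
\E\,1_{|g|>\alpha}\ll n^{3+O(\varepsilon)}(\alpha^{-6}+\alpha^{-4}R^{-1}).
\end{equation}
By subdividing the interval we may assume $R\le n^2$. By changing the $a_\eta$ we may assume that the interval is $[0,R]$. We may also assume that $g$ has at least two terms. Then the second minimum of $\Lambda$ is $O(1)$, so the first is $\gg1/n$. Hence $\Lambda$ has $O(nt)$ nonzero vectors of length at most $t\ll1$, and
\begin{equation}\label{short}
\sum_{\eta\in\Lambda,\ 0<|\eta|\ll1}|\eta|^{-1}\ll n\log2n .
\end{equation}

Take a Schwartz function $\phi$ with $|\phi|\ge1$ on $[0,1]^3$ and with $\widehat\phi$ supported in the unit ball. We apply Lemma 2.2 to $f(x)=\phi(x/R)g(x+(y_0,0))$ and average over $y_0$. A sector $\tau$ of aperture $s$ involves $O(ns)$ terms, so orthogonality in $y_0$ gives
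\[
\E_{y_0}\sum_U|U|E(U)\ll R^3ns .
\]
Let $u_\tau$ be the central slope of $\tau$. Let $n_\tau$ count the nonzero $\eta\in\Lambda$ with
\[
|\eta|\ll(Rs^2)^{-1},\qquad|\eta_2-u_\tau\eta_1|\ll(Rs)^{-1}.
\]
This region contains the projection of the box $U^*$ dual to $U$. Multiply $f_\theta$ by a bump adapted to a translate of $U$, with spectrum in $U^*$. Each term of the product has squared $L^2$ norm $O(|U|)$, and the spectra of the terms overlap at most $1+n_\tau$ times. Summing over translates against the decay of $W_U$, we find
\[
E(U)\ll ns(1+n_\tau).
\]
Thus $\tau$ contributes in Lemma 2.2 only if $n_\tau\ge1$ or $s\ll R^\varepsilon n\alpha^{-2}$. It follows that
\[
\alpha^4\,\E\,1_{|g|>\alpha}\ll R^\varepsilon\sum_s\sum_\tau n^2s^2\big(1_{s\ll R^\varepsilon n\alpha^{-2}}+n_\tau\big).
\]
A given $\eta$ is counted in $n_\tau$ for $O((Rs^2|\eta|)^{-1})$ sectors of aperture $s$. So \eqref{short} gives $\sum_\tau n_\tau\ll n(Rs^2)^{-1}\log2n$, and \eqref{dist} follows.
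\end{proof}

For the rest of the section let $H$ be large, let $H^{2-\varepsilon}\ll M\le H^4$, and put
\begin{equation}\label{par}
A=(MH)^{1/3},\qquad N=H^2/A,\qquad B=MH^{-3}.
\end{equation}
Then $B=A/N^2$, $N=H^{2/3}B^{-1/3}$ and $H^{1/3}\le N\lessapprox A$.

Fix a large constant $K$. Put $D=[1/(2K),2K]\times[-K,K]$ and $\beta_0=1/(8K^2)$. For a lattice $\Lambda$ of covolume $1/N$, the model sum is
\[
F(y,\kappa,\beta)=\sumprim_{\eta\in\Lambda\cap D}e\Big(y\cdot\eta+\frac{\kappa A\eta_2^2}{\eta_1+\beta\eta_2}\Big)\qquad(1/2\le\kappa\le3,\ |\beta|\le2\beta_0).
\]
Let $F_I$ be the part of $F$ with $\eta_2/\eta_1$ in an interval $I$. Define
\[
\mathcal I_p=\sup_\Lambda\E|F|^p,
\]
the average being over $y$, $\kappa\in[1,2]$ and $|\beta|\le\beta_0$.

\medskip\noindent{\bf Lemma 3.2.} {\it If $B\le1$, then $|F_I|\lessapprox N|I|B^{1/6}+B^{-1/2}$.}

\begin{proof}
Put $n=B^{-2/3}$. By subdivision it suffices to show $|F_I|\lessapprox B^{-1/2}$ when $|I|\le n/N$. Take $s_0\in I$. The vectors summed lie in a parallelogram
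\[
|\eta_1|\ll1,\qquad|\eta_2-s_0\eta_1|\ll n/N .
\]
By Minkowski's theorem there is a primitive $b\in\Lambda$ with $|b_1|\le n^{-1/2}$ and $|b_2-s_0b_1|\le n^{1/2}/N$. Complete it to a basis and write $\eta=kb+jb'$. Then $(k,j)=1$ and $|j|=N|\det(b,\eta)|\ll n^{1/2}$. The value $j=0$ contributes $O(1)$.

For $j\ne0$, the variable $k$ runs over an interval of length $L_j$, say. The chords of the parallelogram parallel to $b$ do not lengthen as $|j|$ grows, so comparison with its area gives $\sum_{j\ne0}L_j\ll n$. The second derivative of the phase in $k$ is
\[
2\kappa A\det(b,\eta)^2(\eta_1+\beta\eta_2)^{-3}\asymp Bj^2 .
\]
Remove the condition $(k,j)=1$ by M\"obius inversion and apply van der Corput's second derivative test. This gives
\[
|F_I|\lessapprox1+\sum_{0<|j|\ll n^{1/2}}\big(L_j|j|B^{1/2}+|j|^{-1}B^{-1/2}+1\big)\lessapprox n^{3/2}B^{1/2}+B^{-1/2}\ll B^{-1/2}.\qedhere
\]
\end{proof}

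\noindent{\bf Lemma 3.3.} {\it We have}
\begin{equation}\label{I12}
\mathcal I_{12}\lessapprox N^6+N^9A^{-1}\min(1,B^{1/3}).
\end{equation}
{\it If $B\le1$, then also}
\begin{equation}\label{I6}
\mathcal I_6\lessapprox N^3\big(1+H^{-1/3}B^{-3/4}\big).
\end{equation}

\begin{proof}
Let $\Psi(\kappa,\beta)$ be smooth, supported in $[1/2,3]\times[-2\beta_0,2\beta_0]$, and equal to $1$ on $[1,2]\times[-\beta_0,\beta_0]$. Put $m=\lceil H^\varepsilon\rceil$. Suppose that $I$ has length $\ell$, where $\ell\le m^{-4}$ and $A\ell^3\ge m^4$, and cut $I$ into $m$ equal intervals $I'$. We claim that
\begin{equation}\label{step}
\|\Psi F_I\|_{12}^{12}\ll m^{5+\varepsilon}\sum_{I'}\|\Psi F_{I'}\|_{12}^{12}+H^{-100}.
\end{equation}

Take $s_0\in I$ and write $\eta_2/\eta_1=s=s_0+\ell\sigma$. We have
\begin{equation}\label{lin}
\frac{s^2}{1+\beta s}=\frac{(s-s_0)^2}{(1+\beta s_0)^2(1+\beta s)}+\text{an affine function of }s .
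\end{equation}
Hence the phase equals
\[
\eta_1\big(x_0+x_1\sigma+x_2\sigma^2+x_3\sigma^3+\mathcal E\big),\qquad \mathcal E=\frac{x_3^2\sigma^4}{x_2-x_3\sigma},
\]
where
\[
x_2=\frac{\kappa A\ell^2}{(1+\beta s_0)^3},\qquad x_3=-\frac{\beta\ell x_2}{1+\beta s_0},
\]
and $(x_0,x_1)$ is a fixed linear function of $y$ plus a translation depending on $(\kappa,\beta)$. The map $(\kappa,\beta)\mapsto(x_2,x_3)$ is injective with Jacobian $\asymp A^2\ell^5$. We may therefore compute the norms in the variables $x_i$.

The function $\Psi$ is uniformly smooth in $(x_2/(A\ell^2),\,x_3/(A\ell^3))$. On its support, the first derivatives of $\mathcal E$ in $(x_2,x_3)$ are $O(\ell)$, and those of order $j\ge2$ are $O((A\ell^2)^{1-j})$. Since $A\ell^2\ge m^8$, all derivatives of order $j$ of $\Psi e(\eta_1\mathcal E)$ are $O_j(m^{-4j})$. So, with an error smaller than any fixed power of $1/H$ in $L^{12}$, we may replace $\Psi e(\eta_1\mathcal E)$ by a function with spectrum in the disc of radius $m^{-3}$. Then $\Psi F_{I'}$ has spectrum in a set $\Pi(\sigma_{I'},1/m)$ for the curve $(\sigma,\sigma^2,\sigma^3)$. Lemma 2.1 with $n=3$ gives \eqref{step}.

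Put $\ell_*=\max(A^{-1/3},N^{-1})$. Split $F$ into pieces with $\ell=m^{-4}$ by the triangle inequality, and apply \eqref{step} as long as $\ell\ge m^2\ell_*$. After $O(1/\varepsilon)$ steps we reach a length $\ell\in[\ell_*,m^2\ell_*]$, with
\begin{equation}\label{iter}
\|\Psi F\|_{12}^{12}\lessapprox\ell^{-6}\max_{|I|=\ell}\|\Psi F_I\|_{12}^{12}+1 .
\end{equation}

For fixed $\beta$, use the coordinates $(\eta_1+\beta\eta_2,\,(\eta_2-s_0\eta_1)/\ell)$. By \eqref{lin}, $F_I$ is then a sum of the type in Lemma 3.1, with $n=N\ell$ and $R=A\ell^2=Bn^2$. Hence
\[
\|\Psi F_I\|_{12}^{12}\lessapprox n^3V^6+nB^{-1}V^8,\qquad V=1+\sup|F_I| .
\]
If $B\ge1$ we use $V\ll n$. If $B<1$, then $n^3\ge N/B$ and $N\lessapprox A$ imply $B^{-2/3}\lessapprox n$, so Lemma 3.2 gives $V\lessapprox nB^{1/6}$. In both cases
\[
\|\Psi F_I\|_{12}^{12}\lessapprox n^9\min(1,B^{1/3}).
\]
Since $\ell^{-6}n^9=N^9\ell^3$, \eqref{I12} follows from \eqref{iter}.

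If $B\le1$, the second term of \eqref{I12} is the larger. Lemma 3.1, applied to $F$ itself, gives
\[
\E|F|^6\lessapprox N^3+N^3V^2A^{-1}+V^{-6}N^9A^{-1}B^{1/3}
\]
for any $V\ge1$. The choice $V^8=N^6B^{1/3}$ yields \eqref{I6}.
\end{proof}

\section{Large values and the proof of Theorem 3}

On the half-plane $v_1>0$ we have $h(v)=v_1\varphi(v_2/v_1)$, where $\varphi$ is smooth and $\varphi''>0$. Fix any compact subset $Q_0$ of this half-plane. Let $w$ be supported in $Q_0$ with $\|w\|_{C^3}\ll1$. Define
\[
f(y,t)=\sumprim_{v\in\Z^2}w(v/H)\,e(y\cdot v+th(v)),
\]
and, for an arbitrary fixed $y_0$,
\[
\m(\lambda)=\m(\lambda;H,M)=M^{-1}\big|\{t\in[M,2M]:|f(y_0,t)|>\lambda H^{3/2}\}\big| .
\]
All bounds below are uniform in $w$ and $y_0$. We may assume that $H$ is large.

In the variable $x=H(y,t)$, the function $f$ lives on $\mathcal X=(\R/H\Z)^2\times\R$. Its frequencies lie on the cone of Lemma 2.1 with $\gamma(s)=(s,\varphi(s))$. For a function $g$ on $\mathcal X$ with spectrum in a fixed ball, Bernstein's inequality gives
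\begin{equation}\label{bern}
\int_\R\sup_{x_1,x_2}|g|^6\,dx_3\ll\int_{\mathcal X}|g|^6 .
\end{equation}

\subsection{The sixth and twelfth powers}

\noindent{\bf Lemma 4.1.} {\it The mean of $|f(y_0,t)|^6$ over any interval of length at least $H^3$ is $\lessapprox H^8$.}

\begin{proof}
It suffices to treat an interval of length $H^3$. Multiply $f$ by a Schwartz function of $x_3$ that majorizes the corresponding interval, of length $H^4$, and has spectrum in $[-H^{-4},H^{-4}]$. Apply Lemma 2.1 with $n=2$ and $\delta=H^{-2}$. There are $O(H^2)$ pieces, each with $O(1)$ terms, so the integral of the sixth power over $\mathcal X$ is $\lessapprox H^4\cdot H^2\cdot H^6$. By \eqref{bern}, the integral in $t$ is $\lessapprox H^{11}$.
\end{proof}

Now suppose $H^{2-\varepsilon}\ll M\le H^4$. Use the notation \eqref{par}, and put $\delta=1/A$. Thus
\[
MH\delta^2=A,\qquad MH\delta^3=1 .
\]
Choose $\chi\in C_c^\infty(\R)$ with $\sum_j\chi(s-j)=1$. For $u\in\delta\Z$, define $f_u$ by inserting the factor $\chi((v_2/v_1-u)/\delta)$ in $f$. Then $f=\sum f_u$, where $u$ takes $\asymp A$ values in a fixed interval.

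\medskip\noindent{\bf Lemma 4.2.} {\it Average over these $u$, over $y\in\R^2/\Z^2$ and over $t\in[M/2,3M]$. If the constant $K$ of Section 3 is large enough, then $\E|f_u(y,t)|^p\ll\mathcal I_p$ for $p\ge1$.}

\begin{proof}
Let $Q=[1/K,K]\times[-K,K]$. For a lattice $\Lambda$ of covolume $1/N$ put
\[
\mathcal N(\Lambda)=\E_y\sup_b\Big|\sumprim_{\eta\in\Lambda}b(\eta)\,e(y\cdot\eta+A\eta_2^2/\eta_1)\Big|^p,
\]
where $b$ is supported in $Q$ and $\|b\|_{C^3}\le1$. Let $d\Lambda$ be the $SL_2(\R)$-invariant probability measure on these lattices. We shall prove
\begin{equation}\label{two}
\E|f_u|^p\ll\int\mathcal N(\Lambda)\,d\Lambda\ll\mathcal I_p .
\end{equation}

Let $|u'-u|\le\delta$ and $|\mu|\le1$, and set $r=(t\varphi''(u')/(2M))^{1/3}\asymp1$. Introduce the coordinates
\[
\zeta=\Big(\frac{v_1}{rH},\ \frac{r(v_2-u'v_1)}{\delta H}\Big),\qquad\eta=(\zeta_1+\mu\delta\zeta_2,\ \zeta_2).
\]
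On the support of the weight in $f_u$ we have $\eta\in Q$, if $K$ is large. Taylor's formula at $u'$ gives
\[
th(v)=\text{a linear form in }v\ +\ A\zeta_2^2/\zeta_1+O(MH\delta^3).
\]
Also $A\zeta_2^2/\zeta_1=A\eta_2^2/\eta_1+O(A\delta)$. Both errors are $O(1)$ together with their derivatives in $\eta$, so they can be absorbed into $b$. Therefore $\E_y|f_u(y,t)|^p\ll\mathcal N(\Lambda)$, where
\[
\Lambda=\begin{pmatrix}1/H&0\\0&1/(\delta H)\end{pmatrix}g\Z^2,\qquad
g=\begin{pmatrix}1&\mu\\0&1\end{pmatrix}\begin{pmatrix}1/r&0\\0&r\end{pmatrix}\begin{pmatrix}1&0\\-u'&1\end{pmatrix}.
\]
Average this over $u,u',t,\mu$. The triple $(\mu,r,u')$ has bounded density on a fixed compact set, and it is a system of smooth local coordinates on $SL_2(\R)$. So $g\Z^2$ has bounded density with respect to Haar measure on unimodular lattices. The diagonal matrix in front carries that Haar measure to $d\Lambda$. This proves the first inequality in \eqref{two}.

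For $\kappa\in[1,2]$ and $|\beta|\le\beta_0$ define
\[
q\eta=\big(\kappa^{-1/3}(\eta_1+\beta\eta_2),\ \kappa^{1/3}\eta_2\big).
\]
Then $q\in SL_2(\R)$ and $q^{-1}Q\subset D$. The substitution $\eta\mapsto q\eta$ turns $A\eta_2^2/\eta_1$ into $\kappa A\eta_2^2/(\eta_1+\beta\eta_2)$. The Fourier transform of $b\circ q$ is $O((1+|y|)^{-3})$, uniformly in $b$. Fourier inversion and Minkowski's inequality therefore give
\[
\mathcal N(q\Lambda)\ll\E_y|F(y,\kappa,\beta)|^p .
\]
By invariance, $\int\mathcal N(\Lambda)d\Lambda=\int\E_{\kappa,\beta}\,\mathcal N(q\Lambda)\,d\Lambda\ll\mathcal I_p$.
\end{proof}

\noindent{\bf Lemma 4.3.} {\it Let $H^{2-\varepsilon}\ll M\le H^4$ and $B=MH^{-3}$. Then}
\begin{align}
\m(\lambda)&\lessapprox\lambda^{-12}\big(B+H^{2/3}\min(1,B^{-1/3})\big),\label{m12}\\
\m(\lambda)&\lessapprox\lambda^{-6}\big(H^{-1}+H^{-4/3}B^{-3/4}\big).\label{m6}
\end{align}
{\it The bound \eqref{m6} also holds for $M>H^4$.}

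\begin{proof}
For $B\ge1$, \eqref{m6} follows from Lemma 4.1. We may assume $\lambda\ge1/H$, since otherwise both bounds are trivial.

Put $\alpha=c\,\delta\lambda H^{3/2}$ with a small constant $c$. Let $g_u$ equal $f_u$ where $|f_u|>\alpha$ and $t\in[M/2,3M]$, and let $g_u=0$ elsewhere. In the variable $x$, choose $k_u$ such that $\widehat{k_u}$ is a smooth bump, equal to $1$ on the spectrum of $f_u$ and adapted to $\Pi(u,\delta)$. Then $\|k_u\|_1\ll1$, and $k_u$ decays rapidly beyond distance $\delta^{-2}=(MH)^{2/3}$. Since $f_u=f_u*k_u$, we have
\[
|f_u-g_u*k_u|\ll\alpha+H^{-100}\qquad(M\le t\le2M).
\]
So if $c$ is small, then $|\sum_ug_u*k_u|\ge\lambda H^{3/2}/2$ at every point counted by $\m(\lambda)$. By \eqref{bern} and Lemma 2.1,
\[
MH\,\m(\lambda)\lambda^6H^9\lessapprox A^2\sum_u\int_{\mathcal X}|g_u|^6\ll A^3MH^3\,\E\big(|f_u|^6\,1_{|f_u|>\alpha}\big).
\]
Now use $A=H^2/N$, $\alpha\asymp\lambda NH^{-1/2}$ and Lemma 4.2. We obtain
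\[
\m(\lambda)\lessapprox\lambda^{-6}H^{-1}N^{-3}\mathcal I_6,\qquad\m(\lambda)\lessapprox\lambda^{-12}H^2N^{-9}\mathcal I_{12}.
\]
Lemma 3.3 completes the proof.
\end{proof}

\subsection{The eighth and tenth powers}

\noindent{\bf Lemma 4.4.} {\it Let $S(t)=\sum^*_{v\in\Z^2\cap HQ_0}a_ve(th(v))$ with $|a_v|\le1$. The mean of $|S|^8$ over any interval of length at least $H^{7/2}$ is $\lessapprox H^{12-1/2}$. The mean of $|S|^{10}$ over any interval of length at least $H^{23/6}$ is $\lessapprox H^{15+1/6}$.}

\begin{proof}
Take $y_0=0$ and a weight $w\ge1_{Q_0}$ with slightly larger compact support. By Lemma 2.3 it suffices to prove
\[
\int_0^{H^{7/2}}|f(0,t)|^8dt\lessapprox H^{15},\qquad\int_0^{H^{23/6}}|f(0,t)|^{10}dt\lessapprox H^{19}.
\]
Since $|f|\ll H^2$, Lemma 4.1 handles the range $t\le H^3$. We split the rest into intervals $[M,2M]$. Only the $O(\log H)$ dyadic levels $H^{-1}\le\lambda\ll H^{1/2}$ matter.

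For $1\le B\le H^{1/2}$, Lemma 4.3 gives
\[
\m(\lambda)\lessapprox(\lambda^{-6}H^{-1})^{2/3}(\lambda^{-12}H^{2/3}B^{-1/3})^{1/3}=\lambda^{-8}H^{-4/9}B^{-1/9}.
\]
Hence $\int_M^{2M}|f|^8\lessapprox H^{15}B^{8/9}H^{-4/9}\le H^{15}$. This proves the first assertion, and it also handles $t\le H^{7/2}$ in the second integral.

For $H^{1/2}\le B\le H^{5/6}$, the first assertion and \eqref{m12} give
\[
\m(\lambda)\lessapprox(\lambda^{-8}H^{-1/2})^{1/2}(\lambda^{-12}B)^{1/2}.
\]
Hence $\int_M^{2M}|f|^{10}\lessapprox H^{18}B^{3/2}H^{-1/4}\le H^{19}$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Write $\xi=dv$ with $v$ primitive. Split $\sum_{0<|\xi|\le H}e(th(\xi))$ according to $d$, to the dyadic size $H_1\le H/d$ of $v$, and to four angular regions. After rotating $\Omega$ through a multiple of $\pi/2$, each piece has the form $S(dt)$ of Lemma 4.4 with parameter $H_1$. Its normalized $L^{2k}$ norm on $[0,H^\omega]$ is therefore $\lessapprox H_1^{(4k-1-\omega)/(2k)}$. This exponent exceeds $1$, so the sum of the norms is $\lessapprox H^{(4k-1-\omega)/(2k)}$. Now apply Lemma 2.3.
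\end{proof}

\subsection{A bound for all frequencies}

\noindent{\bf Lemma 4.5.} {\it Let $9\le p<19/2$ and $c_p=(19-2p)/28$, and let $\varepsilon$ be small in terms of $p$. Suppose that either $M\ge H^3$ or $M\gg H^{2-\varepsilon}(1+\lambda^2)$. Then}
\[
\m(\lambda)\ll\lambda^{-p}H^{-c_p}.
\]

\begin{proof}
Since $B\gg H^{-1-\varepsilon}$, \eqref{m6} gives $\m(\lambda)\lessapprox\lambda^{-6}H^{-1/2}$. By taking a weighted geometric mean, it suffices to prove
\[
\m(\lambda)\lessapprox\lambda^{-19/2}.
\]
For this we may assume $\lambda\ge1$. There are four ranges.

If $B\ge H^{5/6}$, Lemma 4.4 gives
\[
\m(\lambda)\lessapprox(\lambda^{-8}H^{-1/2})^{1/4}(\lambda^{-10}H^{1/6})^{3/4}=\lambda^{-19/2}.
\]
If $H^{2/3}\le B\le H^{5/6}$, Lemma 4.4 and \eqref{m12} give
\[
\m(\lambda)\lessapprox(\lambda^{-8}H^{-1/2})^{5/8}(\lambda^{-12}H^{5/6})^{3/8}=\lambda^{-19/2}.
\]
If $H^{-4/9}\le B\le H^{2/3}$, Lemma 4.3 gives
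\[
\m(\lambda)\lessapprox(\lambda^{-6}H^{-1})^{2/5}(\lambda^{-12}H^{2/3})^{3/5}=\lambda^{-48/5}.
\]
Finally, if $B\le H^{-4/9}$, the hypothesis gives $\lambda^2\lessapprox BH$. Then \eqref{m6} yields
\[
\lambda^{48/5}\m(\lambda)\lessapprox(BH)^{9/5}H^{-4/3}B^{-3/4}=B^{21/20}H^{7/15}\le1 .\qedhere
\]
\end{proof}

\section{On the series $s_{k;l}$}

\noindent{\bf Lemma 5.1.} {\it Let $1\le l<k\le9$. The series $s_{k;l}$ converges absolutely, and its terms with $\max|\xi_i|>Y$ have total modulus $O(Y^{-1/60})$.}

\begin{proof}
For dyadic $H$ let $T_H(t)=\sum_{H/2<|\xi|\le H}|a(\xi)|e(th(\xi))$. We use $L^p$ norms with respect to the mean value on $\R$. Theorem 3 bounds in particular the number of exact solutions, so
\[
\|T_H\|_8^8\lessapprox H^{-1/2},\qquad\|T_H\|_{10}^{10}\lessapprox H^{1/6}.
\]
By Cauchy's inequality, $\|T_H\|_k\le\|T_H\|_9\lessapprox H^{-1/54}$.

The terms of $s_{k;l}$ with $H_i/2<|\xi_i|\le H_i$ have total modulus equal to the mean value of $T_{H_1}\cdots T_{H_l}\overline{T_{H_{l+1}}\cdots T_{H_k}}$. By H\"older's inequality this is $O(\prod_iH_i^{-1/60})$. Summing over the $H_i$ gives the lemma.
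\end{proof}

\section{Proofs of Theorem 1 and Theorem 2}

Following the plan of \cite{HB,Z}, we separate a short trigonometric sum from a remainder with small moments. Let $\phi:\R^2\to[0,1]$ be smooth, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $Y\ge2$ put
\begin{gather*}
G(t)=t^{-1/2}P(t^2),\qquad
\mathcal R_1(t)=\frac1\pi\,\mathrm{Re}\sum_{\xi\ne0}\phi(\xi/Y)a(\xi)e(th(\xi)),\\
\mathcal R_2=G-\mathcal R_1 .
\end{gather*}

\subsection{Higher-power moments of $\mathcal R_2$}

\noindent{\bf Lemma 6.1.} {\it For $9\le p<19/2$ there is $\delta_p>0$ such that, for $2\le Y\le M^{\delta_p}$,}
\[
\frac1M\int_M^{2M}|\mathcal R_2|^p\,dt\ll Y^{-\delta_p}.
\]

\begin{proof}
Fix $q\in(p,19/2)$, and take $c=c_q$ and $\varepsilon$ from Lemma 4.5. Put $\varepsilon'=\varepsilon/12$. Assume that $M$ is large and $Y\le M^{\varepsilon'}$. We shall prove that for $\lambda\ge1/Y$,
\begin{equation}\label{tail}
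M^{-1}\big|\{t\in[M,2M]:|\mathcal R_2(t)|>\lambda\}\big|\ll\lambda^{-q}Y^{-c/2}.
\end{equation}
The lemma follows on integrating this over $\lambda\ge Y^{-c/(2q)}$ and using the trivial bound for smaller $\lambda$. Since $\mathcal R_2\ll M^{1/2}$, we may assume $\lambda\ll M^{1/2}$.

We smooth at a scale depending on $\lambda$. Let $\nu=c_1\lambda M^{-1/2}\le1$, with $c_1$ small. Take a smooth $\psi\ge0$ of integral $1$ supported in $\Omega\cap(-\Omega)$, and put $\psi_\nu=\nu^{-2}\psi(\cdot/\nu)$. By convexity,
\[
1_{(t-\nu)\Omega}*\psi_\nu\le1_{t\Omega}\le1_{(t+\nu)\Omega}*\psi_\nu .
\]
We apply Poisson summation to the outer terms and use the classical expansion \cite{He}
\begin{align*}
\widehat{1_\Omega}(\xi)=\frac{1}{2\pi|\xi|^{3/2}}\Big(&\rho(\xi)^{1/2}e\big(\tfrac38-h(\xi)\big)\\
&+\rho(-\xi)^{1/2}e\big(h(-\xi)-\tfrac38\big)\Big)+O(|\xi|^{-5/2}).
\end{align*}
The change of area contributes $O(\nu M^{1/2})$ to $G$. Inserting the factor $\widehat\psi(-\nu\xi)$ in $\mathcal R_1$, and shifting $t$ by $\pm\nu$, changes $\mathcal R_1$ by $O(\nu Y^{3/2})$. Hence
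\[
|\mathcal R_2(t)|\le\max_\pm|\Sigma(t\pm\nu)|+O(\nu M^{1/2}+M^{-1}),
\]
where
\[
\Sigma(t)=\sum_{\xi\ne0}(1-\phi(\xi/Y))\,\widehat\psi(-\nu\xi)\,a(\xi)e(th(\xi)).
\]
For $c_1$ small, the error term is at most $\lambda/4$.

Write $\xi=dv$ with $v$ primitive, and apply a smooth partition of unity to $v$ according to its dyadic size $H$ and to four angular regions. Up to a rotation, each piece of $\Sigma$ has the form
\[
(dH)^{-3/2}f(dz,dt),
\]
with $f$ as in Section 4 and $dH\gg Y$. By the decay of $\widehat\psi$, the pieces with $dH\nu>M^{\varepsilon'}$ contribute $O(M^{-1})$ in total. Put
\[
\lambda_{d,H}=c_2\lambda\,d^{1/4}H^{-c/(4q)},
\]
with $c_2$ small. The series $\sum_{d,H}d^{-5/4}H^{-c/(4q)}$ converges. So if $|\mathcal R_2(t)|>\lambda$, then one of the remaining pieces has $|f(dz,d(t\pm\nu))|>\lambda_{d,H}H^{3/2}$.

The variable $d(t\pm\nu)$ lies in $O(1)$ intervals $[M_1,2M_1]$ with $M_1\asymp dM$. The hypothesis of Lemma 4.5 holds on each of them. Indeed, if $M_1<H^3$, then
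\[
H^2(1+\lambda_{d,H}^2)\ll dH^2\lambda^2Y^2\ll dM^{1+4\varepsilon'}\ll M_1H^\varepsilon .
\]
Thus the left side of \eqref{tail} is
\[
\ll\lambda^{-q}\sum_{dH\gg Y}d^{-q/4}H^{-3c/4}\ll\lambda^{-q}Y^{-c/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem 1}

Take $Y=2$ in Lemma 6.1. Since $\mathcal R_1$ is then bounded, H\"older's inequality gives
\begin{equation}\label{Gp}
\int_M^{2M}|G|^p\,dt\ll M\qquad(0<p<19/2).
\end{equation}
For fixed $Y$, the function $|\mathcal R_1|^p$ is uniformly almost periodic, so its mean over $[M,2M]$ converges as $M\to\infty$. By Lemma 6.1 and \eqref{Gp}, for large $M$ this mean differs from that of $|G|^p$ by at most a constant times a negative power of $Y$. Letting $Y\to\infty$, we see that $M^{-1}\int_M^{2M}|G|^pdt$ converges. Since
\[
\int_1^T|P(x)|^pdx=2\int_1^{\sqrt T}t^{1+p/2}|G(t)|^pdt,
\]
both assertions follow by dyadic summation and integration by parts.\qed

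\subsection{Proof of Theorem 2}

Let $2\le k\le9$ and $2\le Y\le M^{\delta_9}$. By \eqref{Gp}, Lemma 6.1 and H\"older's inequality,
\[
\frac1M\int_M^{2M}G^k\,dt=\frac1M\int_M^{2M}\mathcal R_1^k\,dt+O(Y^{-\delta_9/9}).
\]
Expand $\mathcal R_1^k$ into exponentials. By Lemma 5.1, the terms of frequency zero contribute $(2\pi)^{-k}B_k+O(Y^{-1/60})$. Let $\mu(Y)>0$ be the least modulus of a nonzero frequency in the expansion. The remaining terms contribute $O(Y^{k/2}/(M\mu(Y)))$. Therefore
\[
\frac1M\int_M^{2M}G^k\,dt=\frac{B_k}{(2\pi)^k}+O\Big(Y^{-\delta_9/9}+Y^{-1/60}+\frac{Y^{k/2}}{M\mu(Y)}\Big).
\]
Letting first $M$ and then $Y$ tend to infinity shows that the left side tends to $(2\pi)^{-k}B_k$. Under the extra hypothesis we have $\mu(Y)\gg Y^{-C}$, and taking $Y$ to be a small power of $M$ gives a power saving. Dyadic summation and integration by parts now give \eqref{asym} in both forms.\qed

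\end{document}
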